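\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\vr}{\varrho}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\half}{\tfrac12}
\newcommand{\pa}{\partial}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\un}[1]{\underline{#1}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{Shocks Destroy Uniqueness in the Cauchy Problem\\ for the Einstein--Euler System}
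\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\textbf{Abstract:} Smooth initial data for a self-gravitating perfect fluid determine a unique maximal smooth spacetime. In the presence of shocks one has to work with weak solutions obeying the second law of thermodynamics, and it is natural to ask whether these are still determined by their data. In Newtonian gas dynamics a single shock suffices for a negative answer, as Klingenberg, Kreml, M\'acha and Markfelder \cite{KKMM} showed for the Riemann problem. In this paper we answer the question in general relativity. For a large class of equations of state, piecewise smooth data with a shock along a closed surface have infinitely many admissible developments with $C^{1,1}$ metrics, no two of which embed into a common one. No symmetry is assumed, and the shock may have any shape and strength. We also exhibit Lipschitz continuous fluid data for which uniqueness is lost in finite time.

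\section{Introduction}

A perfect fluid moving in its own gravitational field is described by the Einstein--Euler system
\begin{equation}\label{eq:EE}
G(g)=T,\qquad \Div_g N=0,\qquad\text{where}\quad T=(\vr+p)\,u\otimes u+p\,g^{-1},\quad N=nu .
\end{equation}
The unknowns are a Lorentzian metric $g$ of signature $(-,+,+,+)$, the particle density $n>0$, the entropy per particle $s$, and the four-velocity $u$, which is future directed with $g(u,u)=-1$. Here $G(g)$ is the Einstein tensor, and indices are raised and lowered without comment. The Euler equations $\Div_gT=0$ follow from the Bianchi identity.

The energy density is a given smooth function $\vr=\vr(n,s)>0$, and the pressure is $p=n\pa_n\vr-\vr$. We denote the enthalpy density, the squared sound speed and the Gr\"uneisen coefficient by
\[
w=\vr+p,\qquad c^2=\frac{\pa_np}{\pa_n\vr},\qquad \Gamma=\frac{\pa_sp}{\pa_s\vr},
\]
and we always assume $p>0$, $\pa_s\vr>0$ and $0<c^2<1$. The standard examples are the ideal gas and the linear pressure law,
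\begin{align}
\vr&=mn+n^\gamma e^{(\gamma-1)s},& &m>0,\ 1<\gamma\le2,& &c^2<\Gamma=\gamma-1,\label{eq:ideal}\\
\vr&=(ns)^{1+\sigma},\quad p=\sigma\vr,& &s>0,\ 0<\sigma<1,& &c^2=\Gamma=\sigma.\label{eq:linear}
\end{align}
Weak solutions are called \emph{admissible} if they obey the second law
\begin{equation}\label{eq:entropy}
\Div_g(sN)\ge0 .
\end{equation}

Initial data consist of a three-dimensional manifold $M$, a Riemannian metric $h$, a symmetric tensor $k$ and fluid variables $(n,s,\vv)$. In the spacetime to be found, $M$ has a future unit normal $\nu$, the induced metric $h$ and the second fundamental form $k=\frac12\mathcal L_\nu g$, and $u=\sqrt{1+|\vv|^2}\,\nu+\vv$ on $M$. The data have to satisfy the constraints
\begin{equation}\label{eq:constraints}
{\rm Scal}_h+(\tr k)^2-|k|^2=2T(\nu,\nu),\qquad \Div k-{\rm d}\tr k=T(\nu,\cdot)|_{TM}.
\end{equation}

For smooth data this problem is well understood. Local existence goes back to Four\`es-Bruhat \cite{FB}, and by the argument of Choquet-Bruhat and Geroch \cite{CBG} any two developments of the same data embed into a third one. This is the precise sense in which the theory is deterministic. Fluids, however, form shocks. We refer to Christodoulou \cite{Chr} for Minkowski space, and to Rendall and St\aa hl \cite{RS} for the breakdown of smooth plane symmetric solutions of \eqref{eq:EE}.

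The relativistic jump conditions are due to Taub \cite{Taub}. The natural regularity of the metric at a shock is $C^{1,1}$, see Lichnerowicz \cite{Lich} and Israel \cite{Isr}. Spherically symmetric shock waves were constructed by Cahill and Taub \cite{CT} and by Smoller and Temple \cite{ST}. Existence theorems for discontinuous data were proved by Groah and Temple \cite{GT} in spherical symmetry, by Barnes, LeFloch, Schmidt and Stewart \cite{BLSS} in plane symmetry, and by LeFloch and Rendall \cite{LR} in Gowdy symmetry. To our knowledge two basic questions have remained open. Do piecewise smooth data with a shock have an admissible development when there is no symmetry? And does \eqref{eq:entropy} restore the uniqueness known from the smooth theory?

For the Newtonian Euler equations the answer to the second question is negative. Building on the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DLS1,DLS2}, Chiodaroli, De Lellis and Kreml \cite{CDK} introduced fan subsolutions and found Riemann data and Lipschitz data with infinitely many admissible solutions of the isentropic system. Smooth data were reached in \cite{CKMS}. Every Riemann problem whose classical solution contains a shock was shown to be ill-posed in \cite{KM} for the isentropic system, and in \cite{AKKMM,KKMM} for the full system. More recent work covers contact discontinuities \cite{KS,Hor} and a dense set of data \cite{BM}. In all these papers the geometry is fixed, and we are not aware of a corresponding result for \eqref{eq:EE}.

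We consider \emph{shock data}, see Definition \ref{d:data}. They are smooth on both sides of a closed surface $\Sigma\subset M$, and on $\Sigma$ they satisfy the lowest order conditions which are necessary for the jump to travel as a single shock front. Two developments are called \emph{compatible} if they embed into a common one, see Definition \ref{d:dev}. The main result is the following.

\begin{theorem}\label{t:main}
Let shock data be given, and let $U$ be the length of the component of $\vv$ tangent to $\Sigma$ behind the shock. Assume that the state behind the shock satisfies $c^2\ne\frac13$ and
\begin{equation}\label{eq:H}
D_1:=2(c^2+\Gamma)+(\Gamma-c^2)U^2>0,\qquad D_2:=2-c^2-\Gamma+2(1-\Gamma-2c^2)U^2>0
\end{equation}
at every point of $\Sigma$. Then the data have infinitely many admissible developments with $C^{1,1}$ metrics, and no two of them are compatible.
\end{theorem}

\begin{remark}
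The assumptions hold for \emph{all} shock data in the case of the ideal gas with $\gamma\le\frac43$ and of the linear law with $\sigma<\frac13$. For the remaining values of $\gamma$ and $\sigma$ they hold if $c^2\neq\frac13$ and $U$ is not too large, in particular if $U=0$. In the Newtonian limit $c^2=U=0$ and $\Gamma=1/c_v$, so \eqref{eq:H} becomes the condition $c_v>\frac12$ of \cite{KKMM}.
\end{remark}

The jump need not be present initially.

\begin{theorem}\label{t:lip}
Let $p=\sigma\vr$ as in \eqref{eq:linear}, with $\sigma\ne\frac13$. There are $b>0$ and initial data on $(-b,b)\times\TT^2$, with constant $s$ and Lipschitz continuous $n$ and $\vv$, which have infinitely many pairwise incompatible admissible developments with $C^{1,1}$ metrics.
\end{theorem}

The starting point of the proofs is the key idea of \cite{KKMM}. In a wedge behind the shock, part of the entropy production is given up. The pressure drops, and velocity oscillations supply the missing normal stress and energy. The wedge is then patched to classical solutions.

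Gravity creates two difficulties. First, there are no piecewise constant solutions to start from. Second, we cannot construct the fluid first and the metric afterwards, because a wave equation with a merely bounded source need not have a $C^{1,1}$ solution. We therefore apply convex integration to the metric itself and let $G(g)$ define the fluid. For $c^2\ne\frac13$ the relaxed states fill an open set. Hence no differential equation has to be solved for the subsolution, and the patching becomes a problem about Taylor polynomials along $\Sigma$. In order to bound all second derivatives of $g$, and not only $G(g)$, we use an in-approximation in the sense of Gromov and of M\"uller and \v Sver\'ak \cite{MS} whose amplitudes are summable.

Section \ref{s:prel} contains the definitions and states Proposition \ref{p:ss}, which turns a fan subsolution into a solution. This proposition is proved in Sections \ref{s:osc} and \ref{s:patch}. In Section \ref{s:small} we find the relaxed state in the wedge. Theorems \ref{t:main} and \ref{t:lip} are proved in Sections \ref{s:main} and \ref{s:lip}, and Section \ref{s:conclude} collects some remarks and open cases.

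\section{Preliminaries}\label{s:prel}

\subsection{Admissible Weak Solutions}

\begin{definition}
An admissible weak solution consists of a time oriented Lorentzian metric $g\in W^{2,\infty}_{\rm loc}$ and measurable fluid variables $(n,s,u)$, locally with values in compact sets, such that $G(g)=T$ almost everywhere and
\[
\int N(\varphi)\,{\rm dvol}_g=0,\qquad \int sN(\phi)\,{\rm dvol}_g\le0
\]
for all test functions $\varphi$ and $\phi\geq0$ with compact support in the interior of the spacetime.
\end{definition}

If $g$ is mollified in a chart, the Christoffel symbols converge locally uniformly and the curvature converges in $L^1_{\rm loc}$. Therefore the Bianchi identity, and with it $\Div_gT=0$, holds in the sense of distributions.

\begin{definition}\label{d:dev}
Let the data be continuous outside a possibly empty surface $\Sigma\subset M$. An admissible development is an admissible weak solution on a neighbourhood of $\{0\}\times M$ in $[0,\infty)\times M$, with the above regularity up to $t=0$, such that
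\begin{itemize}
\item $\{0\}\times M$ is a Cauchy surface on which $g$ induces $h$ and $k$,
\item near each point of $\{0\}\times(M\setminus\Sigma)$ the fluid variables are continuous and attain the data.
\end{itemize}
Two developments are compatible if both admit isometric $C^2$ embeddings into a third development which are the identity on $\{0\}\times M$.
\end{definition}

We identify $\Sigma$ with $\{0\}\times\Sigma$. This set has codimension two, so it can be cut out of any test function with an error that is small in $W^{1,1}$. Hence the conservation laws and \eqref{eq:entropy} also hold in the usual integral form with initial terms. Recall also that every neighbourhood of the initial slice contains a smaller one for which the slice is a Cauchy surface.

\subsection{Shock Data}

Let $\Sigma$ be a smooth compact surface without boundary which divides $M$ into two open parts $M_-$ and $M_+$. Assume that the data are smooth on $M_\pm$ up to $\Sigma$ and satisfy \eqref{eq:constraints} there, and that $h\in C^1(M)$ and $k\in C^0(M)$. Near $\Sigma$ we use a smooth collar $(x,y)\in\R\times\Sigma$ such that $\pm x>0$ in $M_\pm$ and $\pa_x$ is the unit normal along $\Sigma$. On $\Sigma$ we put
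\[
\eta=-{\rm d}t^2+{\rm d}x^2+h_\Sigma,
\]
where $h_\Sigma$ is the induced metric. With $g=\eta$ and $\nu=\pa_t$, the one-sided limits of the data define tensors $T_\pm$ and $N_\pm$. We write $[T]=T_+-T_-$, and similarly for other quantities. For a symmetric tensor $A$, the symbol $A^\circ$ denotes the trace-free part of its restriction to $T\Sigma$.

\begin{definition}\label{d:data}
Such data are shock data if there is a smooth function $\mu:\Sigma\to(-1,1)$ such that, with $\xi={\rm d}x-\mu\,{\rm d}t$,
\begin{gather}
[T]\xi=0,\qquad N_-\xi=N_+\xi>0,\qquad s_+>s_-,\label{eq:RH}\\
(1-\mu^2)[\pa_x^2h]^\circ=-2[T]^\circ,\qquad (1-\mu^2)[\pa_xk]^\circ=\mu[T]^\circ.\label{eq:grav}
\end{gather}
The state behind the shock is the one in $M_+$.
\end{definition}

Conditions \eqref{eq:RH} are the Rankine--Hugoniot and entropy conditions. Conditions \eqref{eq:grav} say that no jump of curvature leaves $\Sigma$ along the light cone. They hold for the data induced by any $C^{1,1}$ solution which is smooth on both sides of a single shock front. Indeed, the second derivatives of $g$ then jump by $A\otimes\xi\otimes\xi$ for some $A$. Hence $[\pa_x^2h]^\circ=A^\circ$ and $2[\pa_xk]^\circ=-\mu A^\circ$, while $2[T]^\circ=-(1-\mu^2)A^\circ$ by \eqref{eq:principal} below. In spherical or plane symmetry all terms in \eqref{eq:grav} vanish.

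Examples are easy to find. For $h={\rm d}x^2+f(x)^2|{\rm d}y|^2$ with $y\in\TT^2$, and $k=\kappa(x)h$, the constraints read
\[
3\kappa^2-2f''/f-(f'/f)^2=T(\nu,\nu),\qquad -2\kappa'=T(\nu,\pa_x).
\]
Inserting the two states of any normal shock of special relativity and solving these equations near $x=0$, we obtain shock data.

\subsection{Classical Solutions}

We use two classical existence theorems. For the first see \cite{FB} and \cite[Chapter IX]{CB}. The second is a special case of Riquier's theorem on orthonomic systems, see \cite[Chapter VIII]{Ritt}.

\begin{propo}\label{p:smooth}
Smooth data satisfying \eqref{eq:constraints} are induced by a smooth solution of \eqref{eq:EE} on a neighbourhood of $\{0\}\times M$ in $\R\times M$. In Gaussian coordinates $g=-{\rm d}t^2+h(t)$, with $h(0)=h$ and $\pa_th(0)=2k$.
\end{propo}

\begin{propo}\label{p:goursat}
An analytic system $\pa_aV=F(V,Z,\pa_tV,\pa_aZ)$, $\pa_tZ=\widetilde F(V,Z)$ for vector valued functions of $(t,a)$, with analytic data for $V$ on $\{a=a_0\}$ and for $Z$ on $\{t=0\}$, has an analytic solution near $(0,a_0)$.
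\end{propo}

In a chart, $G(g)=\cG_g(g)+Q(g,\pa g)$ with a smooth function $Q$ and the principal part
\begin{equation}\label{eq:principal}
\begin{split}
\cG_g(b)&=\cR_g(b)-\half\big(\tr_g\cR_g(b)\big)g,\\
\cR_g(b)_{\mu\nu}&=\half g^{\alpha\beta}\big(\pa_\alpha\pa_\mu b_{\beta\nu}+\pa_\alpha\pa_\nu b_{\beta\mu}-\pa_\alpha\pa_\beta b_{\mu\nu}-\pa_\mu\pa_\nu b_{\alpha\beta}\big).
\end{split}
\end{equation}
Let $g$ be constant, let $\xi$ be a covector with $|\xi|_g^2\neq0$, and let $S$ be a symmetric tensor with $S\xi=0$. Substitution into \eqref{eq:principal} shows that
\begin{equation}\label{eq:wave}
A=-\frac{2}{|\xi|_g^2}\Big(S-\half(\tr_gS)g\Big)\qquad\text{satisfies}\qquad \cG_g(\varphi A)=\tau S\quad\text{wherever }\pa^2\varphi=\tau\,\xi\otimes\xi .
\end{equation}

\subsection{Subsolutions}

We first describe the relaxed states. Let $g$ be a Lorentzian scalar product on $\R^4$ for which ${\rm d}t$ is timelike. The future unit vectors form a hyperbolic space $\HH_g$, whose distance is denoted by $d$. For $u\in\HH_g$ put
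\[
K(g,s,n,u)=\big(w\,u\otimes u+p\,g^{-1},\ nu\big).
\]
This is a point in the $14$-dimensional space of pairs $X=(T,N)$, and it lies in the hyperplane
\begin{equation}\label{eq:hyper}
\tr_gT=(3p-\vr)(n,s).
\end{equation}
Let $\cC_r(g,s,n,u)$ be the interior, relative to this hyperplane, of the convex hull of
\[
\{K(g,s,n,u'):d(u',u)<r\}.
\]
Let $\cP$ be the manifold of all $(g,s,n,u)$ with $c^2(n,s)\ne\frac13$. For $W\subset\cP$ we set
\[
\cU_r(W)=\{(g,s,X):X\in\cC_r(g,s,n,u)\text{ for some }(g,s,n,u)\in W\}.
\]

By a \emph{pair of outer solutions} we mean two smooth solutions $(g_\pm,n_\pm,s_\pm,u_\pm)$ on neighbourhoods of $\{0\}\times\ov{M_\pm}$ in $\R\times M$, with ${\rm d}t$ timelike, such that $g_\pm=\eta$ and $\pa g_+=\pa g_-$ on $\Sigma$. Thus
\begin{equation}\label{eq:B}
g_+-g_-=B+O(|(t,x)|^3),
\end{equation}
where $B$ is a tensor valued quadratic form in $(t,x)$ with coefficients depending on $y\in\Sigma$.

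Given smooth functions $-1<\mu_0<\mu_1<1$ on $\Sigma$, we write $\ell_i=x-\mu_it$ and $\xi_i={\rm d}x-\mu_i\,{\rm d}t$. For small $t>0$ the wedge $\Omega_1=\{\mu_0t<x<\mu_1t\}$ separates two regions $\Omega_\pm$ adjacent to $M_\pm$. The next definition adapts the fan subsolutions of \cite{CDK,KKMM}. All its conditions are imposed on $\Sigma$ only.

\begin{definition}\label{d:ss}
An admissible fan subsolution of radius $r\in(0,1]$ for a pair of outer solutions consists of speeds $\mu_0,\mu_1$ as above and smooth fields $s_1,n_1,u_1,T_1,N_1$ along $\Sigma$ with the following properties.
\begin{itemize}
\item Rankine--Hugoniot conditions:
\begin{equation}\label{eq:ssRH}
(T_1-T_-)\xi_0=0,\quad (N_1-N_-)\xi_0=0,\qquad (T_+-T_1)\xi_1=0,\quad (N_+-N_1)\xi_1=0.
\end{equation}
\item Gravitational condition:
\begin{equation}\label{eq:ssgrav}
B^\circ=-\frac{(T_1-T_-)^\circ}{1-\mu_0^2}\,\ell_0^2-\frac{(T_+-T_1)^\circ}{1-\mu_1^2}\,\ell_1^2 .
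\end{equation}
\item Admissibility conditions:
\begin{equation}\label{eq:ssadm}
(s_1-s_-)\,N_1\xi_0>0,\qquad (s_+-s_1)\,N_1\xi_1>0 .
\end{equation}
\item Subsolution condition:
\begin{equation}\label{eq:sssub}
(T_1,N_1)\in\cC_r(\eta,s_1,n_1,u_1),\qquad c^2(n_1,s_1)\ne\tfrac13 .
\end{equation}
\end{itemize}
\end{definition}

\begin{propo}\label{p:ss}
If a pair of outer solutions has an admissible fan subsolution, then there is an admissible weak solution on a neighbourhood of $\{0\}\times M$ in $[0,\infty)\times M$ with the following properties.
\begin{itemize}
\item In $\Omega_-$ it equals the outer solution $(g_-,n_-,s_-,u_-)$.
\item In $\Omega_+$ it equals the pull-back of $(g_+,n_+,s_+,u_+)$ under a smooth diffeomorphism $\Psi$. This map fixes $\{t=0\}$ pointwise, differs from the identity by $O(|(t,x)|^3)$, and can be taken arbitrarily $C^1$-close to the identity.
\item In $\Omega_1$ we have $s=s_1+O(t)$ and $|T-T_1|\le Cr+O(t)$.
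\end{itemize}
In fixed charts of $\Sigma$, the constant $C$ depends only on a compact subset of $\cP$ containing the values of $(\eta,s_1,n_1,u_1)$.
\end{propo}

\section{Oscillation Lemma}\label{s:osc}

The following lemma plays the role which \cite[Lemma 3.7]{CDK} has in the Newtonian theory. We write $|g|=|\det g|$.

\begin{lemma}\label{l:key}
Let $W$ be open and relatively compact in $\cP$. There is a constant $C$ with the following property. Let $\Omega\subset\R^4$ be open and bounded, $0<r\le1$ and $\delta>0$. Let $\ov g,\ov N,s$ be smooth on $\Omega$, put $\ov X=(G(\ov g),\ov N)$, and assume that $(\ov g,s,\ov X)\in\cU_r(W)$ everywhere in $\Omega$. Then there are a symmetric tensor field $\un g\in W^{2,\infty}(\R^4)$ and a vector field $\un N\in L^\infty(\R^4)$ such that:
\begin{enumerate}
\item Both vanish outside $\Omega$, $\|\un g\|_{C^1}<\delta$, and $\pa_\mu\un N^\mu=0$ in $\mathcal D'(\R^4)$.
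\item If $g=\ov g+\un g$ and $\sqrt{|g|}\,N=\sqrt{|\ov g|}\,\ov N+\un N$, then
\[
X:=(G(g),N)=K(g,s,n,u)\qquad\text{a.e. in }\Omega
\]
with measurable $n$ and $u$, and $(g,s,n,u)$ ranges in a compact subset of $\cP$.
\item $|X-\ov X|\le Cr$ a.e. in $\Omega$.
\end{enumerate}
\end{lemma}

\subsection{The Relaxed States}

\begin{lemma}\label{l:hull}
\begin{enumerate}
\item The mean of $K(g,s,n,\cdot)$ with respect to an absolutely continuous probability measure on $\{d(\cdot,u)<r\}$ belongs to $\cC_r(g,s,n,u)$.
\item If $W\subset\cP$ is open, then $\cU_r(W)$ is open in the space of all $(g,s,X)$.
\item Let $X\in\cC_r(g,s,n,u)$ and $r'>0$. Then $X$ is a convex combination of at most $14$ points $X_i\in\cC_{r'}(g,s,n,u_i)$ such that $d(u_i,u)<r$ and
\begin{equation}\label{eq:diff}
X_i-X_l=\big(w'(u_i\otimes u_i-u_l\otimes u_l),\ n'(u_i-u_l)\big)
\end{equation}
with constants $0<w'\le2w$ and $0<n'\le2n$.
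\end{enumerate}
\end{lemma}

\begin{proof}
1. Otherwise there is a non-zero affine function on the hyperplane \eqref{eq:hyper} which is non-negative on the convex hull and vanishes at the mean. Its composition with $K$ is a polynomial of degree at most two in $u'$. This polynomial vanishes on a subset of $\HH_g$ of positive measure, hence on $\HH_g$, so it is a multiple of $g(u',u')+1$. But then the affine function vanishes on the hyperplane, a contradiction.

2. A point $X\in\cC_r(g,s,n,u)$ lies in the interior, relative to \eqref{eq:hyper}, of the convex hull of finitely many points $K(g,s,n,u_i)$ with $d(u_i,u)<r$. Let $(g,s,X)$ vary slightly. Since
\[
\pa_n(3p-\vr)=(3c^2-1)\frac wn\ne0,
\]
we can restore \eqref{eq:hyper} by a small change of $n$. We also normalize $u$ and the $u_i$ with respect to the new $g$. The hyperplane, the vertices and the point $X$ have moved only slightly, so $X$ remains an interior point.

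3. Let $K^\delta(u')$ be the average of $K(g,s,n,\cdot)$ over the ball of radius $\delta\le r'$ around $u'$. It belongs to $\cC_{r'}(g,s,n,u')$ by part 1. Rotational symmetry around $u'$ and \eqref{eq:hyper} give
\[
K^\delta(u')=\big((1+4b_\delta)w\,u'\otimes u'+(p+b_\delta w)g^{-1},\ a_\delta n\,u'\big).
\]
The numbers $a_\delta,b_\delta$ do not depend on $u'$, and $a_\delta\to1$, $b_\delta\to0$ as $\delta\to0$. Take the $u_i$ from part 2. For small $\delta$ the point $X$ lies in the convex hull of the points $X_i=K^\delta(u_i)$, and by Carath\'eodory's theorem $14$ of them suffice.
\end{proof}

\subsection{Plane Waves}

The next lemma is well known, compare \cite[Chapter 3]{Kir}. We include the short proof.

\begin{lemma}\label{l:scalar}
Let $O\subset\R^4$ be open and bounded, $\xi\ne0$, $\tau_-<0<\tau_+$ and $\delta>0$. There is $\varphi\in W^{2,\infty}(\R^4)$, vanishing outside $O$, with $\|\varphi\|_{C^1}<\delta$ and with the following property. On an open subset of $O$ of full measure, $\varphi$ is smooth and
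\begin{equation}\label{eq:two}
\dist\big(\pa^2\varphi,\{\tau_-\xi\otimes\xi,\ \tau_+\xi\otimes\xi\}\big)<\delta .
\end{equation}
\end{lemma}

\begin{proof}
We construct $\varphi_j\in C^\infty_c(O)$ and increasing finite unions of closed cubes $F_j\subset O$ with three properties: $\pa^2\varphi_j$ lies in the open $\delta$-neighbourhood of the segment $[\tau_-,\tau_+]\,\xi\otimes\xi$, inequality \eqref{eq:two} holds for $\varphi_j$ on $F_j$, and $|O\setminus F_j|\le2^{-j}|O|$. We start with $\varphi_0=0$ and $F_0=\emptyset$.

Cover three quarters of $O\setminus F_j$ by finitely many disjoint closed cubes in this set, on each of which $|\pa^2\varphi_j-\tau_0\xi\otimes\xi|<\delta$ for some constant $\tau_0\in(\tau_-,\tau_+)$. On such a cube add $\lambda^{-2}\chi(z)\psi(\lambda\xi\cdot z)$ to $\varphi_j$. Here $0\le\chi\le1$ is a cut-off function equal to $1$ on most of the cube. The function $\psi$ is smooth and periodic, and $\tau_0+\psi''$ takes values in $[\tau_-,\tau_+]$ and equals $\tau_\pm$ on most of a period.

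The Hessian changes by $\chi\psi''\,\xi\otimes\xi+O(\lambda^{-1})$. For large $\lambda$ it stays in the neighbourhood of the segment, and \eqref{eq:two} holds on more than half of $O\setminus F_j$. This defines $\varphi_{j+1}$ and $F_{j+1}$, and we may assume $\|\varphi_{j+1}-\varphi_j\|_{C^1}<2^{-j-1}\delta$. The limit $\varphi$ belongs to $W^{2,\infty}$ and equals $\varphi_j$ on $F_j$.
\end{proof}

\subsection{Proof of Lemma \ref{l:key}}

Put $r_j=2^{-j}r$, $W_0=W$ and
\[
W_{j+1}=\{(g,s,n,u'):d(u',u)<r_j\text{ for some }(g,s,n,u)\in W_j\}.
\]
These sets are open. Since $\sum r_j\le2$, they lie in one compact subset of $\cP$, and the constants $C$ below depend only on it.

We construct pairs $(g_j,N_j)$, beginning with $(\ov g,\ov N)$, which are smooth on open sets $O_j\subset\Omega$ of full measure. On $O_j$ the state $X^j=(G(g_j),N_j)$ will satisfy $(g_j,s,X^j)\in\cU_{r_j}(W_j)$.

Suppose that the $j$-th pair is given. Fix $z_0\in O_j$ and write $g_*=g_j(z_0)$. Lemma \ref{l:hull} with $r'=r_{j+1}$ yields $X^j(z_0)=\sum_i\lambda_iX_i$, where $(g_*,s(z_0),X_i)\in\cU_{r_{j+1}}(W_{j+1})$. Let $O$ be a small ball around $z_0$ whose closure lies in $O_j$.

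Assume that two weights $\lambda_i,\lambda_l$ are positive, and put $(\hat T,\hat N)=X_i-X_l$. Choose a covector $\xi\neq0$ which annihilates $u_i$ and $u_l$. It is spacelike, so we can normalize it by $|\xi|_{g_*}=1$, and then $|\xi|\le C$. By \eqref{eq:diff},
\[
\hat T\xi=0,\qquad \hat N\xi=0,\qquad \tr_{g_*}\hat T=0,\qquad |\hat T|+|\hat N|\le Cr_j .
\]
Take $\varphi$ from Lemma \ref{l:scalar} with $\tau_-=-\lambda_i$ and $\tau_+=\lambda_l$. Moving indices with $g_*$, set
\[
\un g_{\mu\nu}=-2\varphi\,\hat T_{\mu\nu},\qquad
\un N^\mu=\sqrt{|g_*|}\,\big(\hat N^\mu\xi^\nu-\hat N^\nu\xi^\mu\big)\xi^\alpha\,\pa_\nu\pa_\alpha\varphi .
\]
The field $\un N$ is divergence free by antisymmetry. By \eqref{eq:wave}, the frozen state
\begin{equation}\label{eq:frozen}
X^j(z_0)+\big(\cG_{g_*}(\un g),\ \un N/\sqrt{|g_*|}\big)
\end{equation}
is as close as we wish to $X^j(z_0)+\tau_\pm(X_i-X_l)$ on two disjoint open sets which fill $O$ up to a null set. Each of these two points is a convex combination with one point fewer. We repeat the step in both open sets and add the perturbations. After at most $13$ rounds, \eqref{eq:frozen} is as close as we wish to the set of the points $X_i$, on an open subset of $O$ of full measure where the perturbations are smooth. Moreover
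\begin{equation}\label{eq:incr}
|\pa^2\un g|+|\un N|\le Cr_j,
\end{equation}
and $\|\un g\|_{C^1}$ is as small as we wish.

Define $g_{j+1}=g_j+\un g$ and $\sqrt{|g_{j+1}|}\,N_{j+1}=\sqrt{|g_j|}\,N_j+\un N$ on $O$. Recall that $G(g)=\cG_g(g)+Q(g,\pa g)$ and that $g_j,N_j,s$ are smooth on $\ov O$. Hence the true state $X^{j+1}$ differs from \eqref{eq:frozen} by a quantity which tends to zero uniformly with the radius of $O$ and with $\|\un g\|_{C^1}$. The set $\cU_{r_{j+1}}(W_{j+1})$ is open. So for every sufficiently small ball around $z_0$ we can achieve
\[
(g_{j+1},s,X^{j+1})\in\cU_{r_{j+1}}(W_{j+1}),\qquad |X^{j+1}-X^j|\le Cr_j
\]
on an open subset of full measure, together with $\|\un g\|_{C^1}<2^{-j-2}\delta$. By Vitali's theorem, countably many disjoint balls of this kind cover $O_j$ up to a null set. The sum of the corresponding perturbations satisfies the same bounds, and its second component is divergence free. This completes the inductive step.

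By \eqref{eq:incr} the accumulated perturbations converge in $W^{2,\infty}\times L^\infty$. This gives properties 1 and 3, and $X^j\to X$ almost everywhere. At almost every point, $X^j$ is within $Cr_j$ of $K(g_j,s,n_j,u_j)$ for some $(g_j,s,n_j,u_j)\in W_j$. Compactness then gives $X=K(g,s,n,u)$. Finally, $n$ and $u$ are measurable because $N=nu$. \qed

\section{Patching: Proof of Proposition \ref{p:ss}}\label{s:patch}

We extend the fan subsolution from $\Sigma$ into the wedge and then apply Lemma \ref{l:key}. Indices $a,b$ refer to $(t,x)$, indices $I,J$ to directions tangent to $\Sigma$, and $\Box=\pa_x^2-\pa_t^2$.

\subsection{The Metric}

Suppose that two smooth metrics equal $\eta$ on $\Sigma$ and differ by $R+O(|(t,x)|^3)$, with $R$ quadratic in $(t,x)$. Then their Einstein tensors differ on $\Sigma$ by $\cG_\eta(R)$, where only the derivatives in $t$ and $x$ contribute. In particular,
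\begin{equation}\label{eq:GB}
\cG_\eta(B)=T_+-T_- .
\end{equation}
Let $A_0$ and $A_1$ be given by \eqref{eq:wave} for $(S,\xi)=(T_1-T_-,\xi_0)$ and $(T_+-T_1,\xi_1)$, which is possible by \eqref{eq:ssRH}. Put
\[
R=B-\half A_0\ell_0^2-\half A_1\ell_1^2 .
\]
Then $\cG_\eta(R)=0$, and so $\cR_\eta(R)=0$. In addition, $R^\circ=0$ by \eqref{eq:ssgrav}.

We claim that $R$ can be removed by a change of coordinates. Let $\theta$ be the trace of $R_{IJ}$, and let $\kappa=\pa_t^2R_{xx}-2\pa_t\pa_xR_{tx}+\pa_x^2R_{tt}$. By \eqref{eq:principal}, the three blocks of the equation $\cR_\eta(R)=0$ read
\[
\Box R_{IJ}=0,\qquad \kappa\,\eta_{ab}=\pa_a\pa_b\theta,\qquad \pa^b(\pa_aR_{bI}-\pa_bR_{aI})=0 .
\]
The first gives $\Box\theta=0$, so the trace of the second gives $\kappa=0$. Hence $\theta=0$ and $R_{IJ}=0$. By the third, the linear form $\pa_tR_{xI}-\pa_xR_{tI}$ is constant and therefore zero. The Poincar\'e lemma and Saint-Venant's criterion $\kappa=0$ now yield
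\[
R_{\mu\nu}=\pa_\mu\zeta_\nu+\pa_\nu\zeta_\mu
\]
with a homogeneous cubic $\zeta(t,x)$, where $y$ is treated as a parameter. Since Killing fields are affine, $\zeta$ is unique. It thus depends linearly on $R$ and smoothly on $y$.

Write $\zeta=\zeta'+\ell_1^3\zeta''$, where $\zeta''$ is the value of $\zeta$ at $(t,x)=(0,1)$. Then $\zeta'$ vanishes for $t=0$. The contribution of $\ell_1^3\zeta''$ to $R$ is absorbed by adding $6(\xi_1\otimes\zeta''+\zeta''\otimes\xi_1)$ to $A_1$. Let $\Psi$ be the time-one flow of the vector field $-\zeta'$, cut off outside a small neighbourhood of $\Sigma$. This map has the properties stated in the proposition. Pulling back by $\Psi$ subtracts $\pa_\mu\zeta'_\nu+\pa_\nu\zeta'_\mu$ from $B$, and it does not change the data induced on $t=0$. From now on the index $+$ refers to the pulled back solution, so that
\[
g_+-g_-=\half A_0\ell_0^2+\half A_1\ell_1^2+O(|(t,x)|^3).
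\]

The functions $\ell_0,\ell_1$ can replace $t,x$ as coordinates, and each cubic monomial in them is divisible by $\ell_0^2$ or by $\ell_1^2$. By Taylor's formula, $A_0$ and $A_1$ therefore have smooth extensions to a neighbourhood of $\Sigma$ for which the last identity holds without remainder. Put
\[
g_1=g_-+\half A_0\ell_0^2=g_+-\half A_1\ell_1^2 .
\]
This metric is smooth, and $G(g_1)=T_1$ on $\Sigma$. It agrees to first order with $g_-$ on $\{\ell_0=0\}$ and with $g_+$ on $\{\ell_1=0\}$. Hence the metric $\ov g$ which equals $g_-,g_1,g_+$ in $\Omega_-,\Omega_1,\Omega_+$ is of class $C^{1,1}$.

\subsection{The Particle Current}

Let $\alpha_\pm$ be the contraction of $N_\pm$ with the volume form of $g_\pm$. (If $\Sigma$ is not orientable, the forms are twisted by its orientation bundle.) These three-forms are closed. Since $\Sigma$ has dimension two, the radial homotopy in $(t,x)$ gives $\alpha_+-\alpha_-={\rm d}\beta$ with a smooth two-form $\beta$ which vanishes at the points of $\Sigma$. Write $\beta=\ell_0\beta_0+\ell_1\beta_1$. For a one-form $\omega$ on $\Sigma$ put
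\[
\alpha_1=\alpha_-+{\rm d}\big(\ell_0\beta_0+\ell_0\,{\rm d}\ell_1\wedge\omega\big)=\alpha_++{\rm d}\big(-\ell_1\beta_1+\ell_0\,{\rm d}\ell_1\wedge\omega\big).
\]
This form is closed. It has the same pull-back to $\{\ell_0=0\}$ as $\alpha_-$, and the same pull-back to $\{\ell_1=0\}$ as $\alpha_+$. Hence the vector field $\ov N$ which corresponds to $\alpha_-,\alpha_1,\alpha_+$ in the three regions satisfies $\Div_{\ov g}\ov N=0$ in the sense of distributions.

By \eqref{eq:ssRH}, the value on $\Sigma$ of the middle piece of $\ov N$ differs from $N_1$ by a vector annihilated by $\xi_0$ and $\xi_1$, that is, by a vector tangent to $\Sigma$. The form $\omega$ contributes $\xi_0\wedge\xi_1\wedge\omega$ to $\alpha_1$ on $\Sigma$, which corresponds to an arbitrary tangent vector. We choose $\omega$ so that the value is $N_1$.

\subsection{Oscillations and Admissibility}

Put $\tilde s=s_1(y)+Lt$. The constant $L$ is so large that ${\rm d}\tilde s(u)\ge0$ for every vector $u$ which is future timelike for some metric close to $\eta$. Let $s$ equal $s_-,\tilde s,s_+$ in $\Omega_-,\Omega_1,\Omega_+$.

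Up to a null set, $\Sigma$ is a disjoint union of finitely many open sets, each relatively compact in a chart. We divide $\Omega_1\cap\{t<\tau\}$ accordingly. Let $W$ be a relatively compact open neighbourhood in $\cP$ of the values of $(\eta,s_1,n_1,u_1)$. By \eqref{eq:sssub} and the openness of $\cU_r(W)$, Lemma \ref{l:key} applies to every piece if $\tau$ is small. Adding the perturbations, we obtain a $C^{1,1}$ metric $g$ and fluid variables which solve \eqref{eq:EE} and have the three listed properties.

It remains to check \eqref{eq:entropy}. In a chart,
\[
s\sqrt{|g|}\,N=s\sqrt{|\ov g|}\,\ov N+\tilde s\,\un N .
\]
The function $\tilde s$ is smooth and $\un N$ is divergence free. Moreover, smooth solutions transport their entropy. The divergence of the above field is therefore
\[
\mathbf 1_{\Omega_1}\sqrt{|g|}\,N(\tilde s)+\sqrt{|\ov g|}\Big((\tilde s-s_-)\ov N(\ell_0)\,\delta(\ell_0)+(s_+-\tilde s)\ov N(\ell_1)\,\delta(\ell_1)\Big).
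\]
The first term is non-negative by the choice of $L$. The coefficients of the two Dirac measures are positive on $\Sigma$ by \eqref{eq:ssadm}, and hence also for small $t$. \qed

\section{Smallness Result}\label{s:small}

We now replace a fluid state by a nearby relaxed state which has lower entropy and the same fluxes through every hypersurface containing $\Sigma$. This is the relativistic counterpart of the computation in \cite[Section 3]{KKMM}. Let $\Pi$ be the inverse of $h_\Sigma$, regarded as a spacetime tensor.

\begin{theorem}\label{t:small}
Let $(n_*,s_*,u_*)$ be a smooth fluid state along $\Sigma$ which satisfies $c^2\ne\frac13$ and \eqref{eq:H}, and let $(T_*,N_*)=K(\eta,s_*,n_*,u_*)$. For all small $\ep>0$ there are smooth fields $s_1,n_1,T_1,N_1$, differing from $s_*,n_*,T_*,N_*$ by $O(\ep)$, such that
\begin{equation}\label{eq:small}
T_1-T_*\text{ is a multiple of }\Pi,\qquad N_1-N_*\text{ is tangent to }\Sigma,\qquad s_1<s_*,
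\end{equation}
and such that \eqref{eq:sssub} holds with $u_1=u_*$ and $r=C\sqrt\ep$.
\end{theorem}

The rest of this section is devoted to the proof. We drop the star.

\subsection{Ansatz}

Fix $y\in\Sigma$. Let $u^\top$ be the component of $u$ tangent to $\Sigma$, so that $|u^\top|=U$. The orthogonal complement $E$ of $u$ is a Euclidean space with inverse metric $\Delta=\eta^{-1}+u\otimes u$. Let $f\in E$ be the unit vector in the span of $\pa_t,\pa_x$ with ${\rm d}x(f)>0$, and let $E'$ be its orthogonal complement in $E$.

The unknowns are three numbers $\hat n,\hat s,\beta$, a vector $V\in E'$ and a positive definite tensor
\[
S=w^{-1}f\otimes f+S',\qquad S'\text{ a symmetric tensor over }E'.
\]
These are eight real unknowns. Let $\omega$ be uniformly distributed in the ball of radius $\sqrt5$ in $E$, so that its covariance is $\Delta$. We put
\[
q=\ep V+\sqrt\ep\,S^{1/2}\omega,\qquad u'=\sqrt{1+|q|^2}\,u+q,
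\]
and, with $\langle\cdot\rangle$ denoting the mean,
\[
n_1=n+\ep\hat n,\qquad s_1=s+\ep\hat s,\qquad (T_1,N_1)=\big\langle K(\eta,s_1,n_1,u')\big\rangle .
\]
As long as the unknowns stay bounded, Lemma \ref{l:hull} gives \eqref{eq:sssub} with $r=C\sqrt\ep$ for small $\ep$. We have to solve
\begin{equation}\label{eq:system}
\ep^{-1}(T_1-T)=\beta\Pi,\qquad \ep^{-1}(N_1-N)\in T_y\Sigma .
\end{equation}
All terms are invariant under the reflection $f\mapsto-f$. So the first condition consists of seven scalar equations, and the second of one.

\subsection{Equations}

The means are analytic in $\sqrt\ep$, and they are even because of the symmetry $\omega\mapsto-\omega$. Hence the left-hand sides of \eqref{eq:system} extend smoothly to $\ep=0$, where they equal
\begin{align*}
\hat T&=(\hat\vr+w\tr S)\,u\otimes u+w(u\otimes V+V\otimes u)+wS+\hat p\,\Delta,\\
\hat N&=(\hat n+\half n\tr S)\,u+nV .
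\end{align*}
Here the variations of energy density and pressure are
\begin{equation}\label{eq:thermo}
\hat\vr=\frac wn\hat n+\pa_s\vr\,\hat s,\qquad \hat p=c^2\frac wn\hat n+\Gamma\,\pa_s\vr\,\hat s .
\end{equation}

Let $\Pi_E$ be the orthogonal projection of the tensor $\Pi$ to $E$. Its eigenvalues are $0$, with eigenvector $f$, and $1$ and $1+U^2$. Splitting $\hat T=\beta\Pi$ along $u$ and $E$, we find the equivalent conditions
\begin{equation}\label{eq:T0}
\hat p=-1,\qquad wS=\Delta+\beta\Pi_E,\qquad wV=-\beta(u^\top+U^2u),\qquad \hat\vr+w\tr S=\beta U^2 .
\end{equation}
With this $V$, the vector $\hat N$ is tangent to $\Sigma$ if and only if
\[
\frac wn\hat n=\beta U^2-\half w\tr S .
\]
The last condition in \eqref{eq:T0} then becomes
\begin{equation}\label{eq:shat}
\pa_s\vr\,\hat s=-\half w\tr S .
\end{equation}
Thus all unknowns are expressed by $\beta$, and $w\tr S=3+\beta(2+U^2)$. By \eqref{eq:thermo}, the remaining condition $\hat p=-1$ reads
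\[
-1=c^2\beta U^2-\half(c^2+\Gamma)\big(3+\beta(2+U^2)\big),\qquad\text{that is,}\qquad \beta=\frac{2-3(c^2+\Gamma)}{D_1}.
\]
So for $\ep=0$ the system \eqref{eq:system} consists of eight affine equations in eight unknowns and has exactly one solution. Its linear part is therefore invertible.

\subsection{Subsolution Condition and Entropy}

By \eqref{eq:T0} the eigenvalues of $wS$ are
\[
1,\qquad 1+\beta,\qquad 1+\beta(1+U^2)=\frac{D_2}{D_1}.
\]
The second lies between the other two, so $S$ is positive definite by \eqref{eq:H}. In turn, \eqref{eq:shat} gives $\hat s<0$.

The implicit function theorem and the compactness of $\Sigma$ now provide a solution of \eqref{eq:system} for all small $\ep$. It is locally unique and hence smooth in $(\ep,y)$, and it still satisfies $S>0$ and $\hat s<0$. This proves Theorem \ref{t:small}. \qed

\section{Proof of Theorem \ref{t:main}}\label{s:main}

\subsection{Outer Solutions}

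The wedge lies inside the light cone of $\Sigma$, so the data on $M_+$ do not determine a solution in all of $\Omega_+$. We first extend them across $\Sigma$ without violating the constraints. Extend $h,k,s$ smoothly and arbitrarily from $\ov{M_+}$ to a neighbourhood, and regard \eqref{eq:constraints} as four equations for $(n,\vv)$.

At fixed $s$ the map $(n,u)\mapsto T\nu$ has an invertible differential. To see this, write $\nu$ as a multiple of $u+e$, with $e\perp u$ and $|e|<1$. A variation $(\hat\vr,\hat u)$ in the kernel satisfies $w\hat u=c^2\hat\vr\,e$ and $\hat\vr=w\,\hat u\cdot e$, so it vanishes because $c^2|e|^2<1$. By the implicit function theorem, $(n,\vv)$ extends smoothly to a smaller neighbourhood of $\ov{M_+}$ in such a way that \eqref{eq:constraints} holds.

We treat $M_-$ in the same way and apply Proposition \ref{p:smooth} to both sets of data. Since $h\in C^1$ and $k\in C^0$, the two solutions in Gaussian coordinates form a pair of outer solutions. In \eqref{eq:B} the coefficients of $x^2$ and $xt$ are $\frac12[\pa_x^2h]$ and $2[\pa_xk]$. Moreover $-\frac12\Box B^\circ=[T]^\circ$ by \eqref{eq:GB}, and this fixes the coefficient of $t^2$ in $B^\circ$. Using \eqref{eq:grav} we obtain
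\begin{equation}\label{eq:Bcirc}
B^\circ=-\frac{[T]^\circ}{1-\mu^2}\,(x-\mu t)^2 .
\end{equation}

\subsection{A Particular Fan Subsolution}

Let $v_+={\rm d}x(u_+)/{\rm d}t(u_+)$. By \eqref{eq:RH} we have $\mu<v_+<1$. We choose
\[
\mu_0=\mu,\qquad \mu_1=\half(\mu+v_+),
\]
so that $N_+\xi_0>0$ and $N_+\xi_1>0$. Apply Theorem \ref{t:small} with $(n_*,s_*,u_*)=(n_+,s_+,u_+)$. Since $\Pi\xi_i=0$ and $\Pi^\circ=0$, conditions \eqref{eq:ssRH} and \eqref{eq:ssgrav} follow from \eqref{eq:small}, \eqref{eq:RH} and \eqref{eq:Bcirc}. For small $\ep$ we have $s_-<s_1<s_+$ and $N_1\xi_i=N_+\xi_i>0$, which gives \eqref{eq:ssadm}.

Proposition \ref{p:ss} thus yields an admissible development for each small $\ep>0$. We denote its metric by $g^\ep$.

\subsection{Incompatibility}\label{ss:distinct}

We must make sure that these spacetimes differ by more than a change of coordinates. Fix $y\in\Sigma$ and a chart around it, and consider
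\[
m(\ep)=\operatorname*{ess\,lim\,sup}_{z\to y,\ t>0}\ \dist\big(G(g^\ep)(z),\{T_-(y),T_*(y),T_+(y)\}\big).
\]
By Proposition \ref{p:ss}, $m(\ep)\le C\sqrt\ep$.

We claim that $m(\ep)>0$ for small $\ep$. In the wedge, $T$ stays within $C\sqrt\ep$ of $T_*(y)$ near $y$. So if $m(\ep)=0$, then $T\to T_*(y)$ as $z\to y$ in $\Omega_1$, outside a null set. The tensor $T$ determines $u$ and $\vr$ through its timelike eigenvector and eigenvalue. Hence $u\to u_*$ and $\vr\to\vr_*$. As $s\to s_1<s_*$, the particle density tends to a value $n'>n_*$. Now rescale the equation $\Div_gN=0$ around $y$. In the limit we obtain a piecewise constant divergence free field, and so $n'u_*\xi_0=N_-\xi_0$. This contradicts $N_-\xi_0=n_*u_*\xi_0>0$.

We can therefore choose a sequence $\ep_j\to0$ for which the numbers $m(\ep_j)$ are distinct. Suppose that two of the corresponding developments have embeddings $\Theta_1,\Theta_2$ into a third one. Near $y$ the map $\Theta=\Theta_2^{-1}\circ\Theta_1$ is an isometry which fixes the initial slice and hence its unit normal at $y$. Thus
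\begin{equation}\label{eq:Theta}
\Theta(y)=y,\qquad {\rm d}\Theta(y)={\rm id}.
\end{equation}
The transformation law for the Christoffel symbols shows that $\Theta\in C^{2,1}$, so $\Theta$ preserves the Einstein tensor almost everywhere. By \eqref{eq:Theta} the two values of $m$ coincide, a contradiction. \qed

\section{Proof of Theorem \ref{t:lip}}\label{s:lip}

As in \cite{CDK}, we generate a jump by focusing. Here two compression waves travel into a Friedmann universe and focus on the torus $\Sigma=\{t=x=0\}$. The initial slice will be $\{t=-\tau\}$ for a small $\tau>0$.

\subsection{Equations in Plane Symmetry}

We look for solutions with $s=1$ and
\[
g=e^{2\phi}(-{\rm d}t^2+{\rm d}x^2)+e^{2\chi}|{\rm d}y|^2,\qquad u=e^{-\phi}(\cosh\psi\,\pa_t+\sinh\psi\,\pa_x),
\]
where $y\in\TT^2$ and $\phi,\chi,\psi,\vr$ depend on $(t,x)$. With $|\pa\chi|^2=(\pa_x\chi)^2-(\pa_t\chi)^2$ one has
\[
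g^{ab}G_{ab}=2e^{-2\phi}\big(\Box\chi+2|\pa\chi|^2\big),\qquad G_{IJ}=e^{2\chi-2\phi}\big(\Box\phi+\Box\chi+|\pa\chi|^2\big)\delta_{IJ},\qquad G_{aI}=0.
\]
Put $H=G-T$. We first solve the reduced system
\begin{equation}\label{eq:reduced}
g^{ab}H_{ab}=0,\qquad H_{IJ}=0,\qquad \Div_gT=0 .
\end{equation}
For Lipschitz continuous flows with constant $s$, the last equation implies $\Div_gN=0$.

The first two equations are wave equations for $\chi$ and $\phi$. The third is the one-dimensional Euler system of special relativity, with source terms containing $\pa\phi$ and $\pa\chi$. Its Riemann invariants and characteristic speeds are
\[
I_\pm=\psi\pm\frac{\sqrt\sigma}{1+\sigma}\log\vr,\qquad \lambda_\pm=\tanh(\psi\pm\psi_0),\qquad\text{where }\tanh\psi_0=\sqrt\sigma .
\]
We introduce $\phi_\pm=(\pa_t\pm\pa_x)\phi$ as further unknowns. We impose $(\pa_t+\pa_x)\phi=\phi_+$ and use the wave equation to express $(\pa_t\mp\pa_x)\phi_\pm$. The same is done for $\chi$. With $V=(I_+,\phi,\chi,\phi_\pm,\chi_\pm)$ we arrive at a diagonal system
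\begin{equation}\label{eq:diag}
(\pa_t+\kappa_i\pa_x)V_i=F_i(V,I_-),\qquad (\pa_t+\lambda_-\pa_x)I_-=F_0(V,I_-)
\end{equation}
with analytic right-hand sides and $\kappa_i\in\{\lambda_+,1,-1\}$. If the $\lambda_-$-characteristics are written as $x=x(t,a)$, this becomes
\begin{equation}\label{eq:char}
\pa_aV_i=\pa_ax\,\frac{F_i-\pa_tV_i}{\kappa_i-\lambda_-},\qquad \pa_tI_-=F_0,\qquad \pa_tx=\lambda_- .
\end{equation}
Proposition \ref{p:goursat} applies to \eqref{eq:char} with $Z=(I_-,x)$. Wherever $\pa_ax\ne0$, a solution of \eqref{eq:char} yields a solution of \eqref{eq:diag}.

\subsection{The Compression Waves}

Let $(V^F,I^F_-)(t)$ be a spatially flat Friedmann solution, with $\psi=0$, $\phi=\chi$ and $\phi(0)=0$. We use it in the region $|x|\le-\sqrt\sigma\,t$, $t<0$.

Next we solve \eqref{eq:char} near $(0,0)$ with
\[
V(t,0)=V^F(t),\qquad I_-(0,a)=I^F_-(0)-a,\qquad x(0,a)=0 .
\]
By uniqueness for ordinary differential equations, $I_-(t,0)=I_-^F(t)$ and $x(t,0)=-\sqrt\sigma\,t$. Since $\pa_ax(0,a)=0$, the function $V(0,a)$ is constant. Hence $\psi(0,a)=-a/2$ and $\pa_a\lambda_-(0,a)<0$, and
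\[
\pa_ax=t\big(\pa_a\lambda_-(0,a)+O(t)\big)>0\qquad\text{for small }t<0 .
\]
Fix a small $a_0>0$. The range $0\le a\le a_0$ describes a fan to the right of the Friedmann region which focuses at the origin.

Finally we solve \eqref{eq:char} near $(0,a_0)$. The data are the function $V(t,a_0)$ just found, the constant value $I_-(0,a)=I_-^F(0)-a_0$, and $x(0,a)=a-a_0$. Now $\pa_ax>0$, so we obtain an analytic solution of \eqref{eq:diag} on a full neighbourhood of the origin of the $(t,x)$-plane. We label it by $+$ and use it to the right of the fan, to which it attaches continuously. For $x<0$ we take the mirror image, and we label the reflected outer solution by $-$.

For $t<0$ near the origin we have built a locally Lipschitz solution of \eqref{eq:diag}. By \eqref{eq:char} the quotient $\pa_aV/\pa_ax$ is bounded, so $V$ is Lipschitz continuous up to $t=0$.

It remains to recover \eqref{eq:EE}. By symmetry we may consider $x\ge0$. The quantities $\phi_--(\pa_t-\pa_x)\phi$ and $\chi_--(\pa_t-\pa_x)\chi$ are annihilated by $\pa_t+\pa_x$, and they vanish in the Friedmann region. Near the origin, both null lines through any point with $|x|<-t$ meet that region. So the two quantities vanish in the fan and in an open part of the outer solution, and by analyticity in all of the latter. Therefore $g\in C^{1,1}$ up to $t=0$, and \eqref{eq:reduced} holds.

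By the Bianchi identity $\Div_gH=0$. In view of \eqref{eq:reduced} this means that
\[
(\pa_t\mp\pa_x)\big(e^{2\chi}H(\pa_t\pm\pa_x,\pa_t\pm\pa_x)\big)=0 .
\]
The same argument as before gives $H=0$.

\subsection{After the Focusing Time}

On $\Sigma$ the metrics $g_\pm$ and their first derivatives agree with those of the Friedmann solution, so we have a pair of outer solutions. The two states on $\Sigma$ have the same $n$ and $s$, and they move towards each other with speed $\tanh(a_0/2)$.

They can be connected by two shocks enclosing a state at rest. We recall the classical computation. In the frame of a shock, where the fluid has speed $v$, the conditions on $T$ say that
\[
\frac{\vr v}{1-v^2}\qquad\text{and}\qquad \frac{\vr(v^2+\sigma)}{1-v^2}
\]
are continuous. They are satisfied by speeds $v\in(\sqrt\sigma,1)$ in front of the shock and $v_*=\sigma/v$ behind it, with a suitable $\vr_*$. The relative speed $(v-v_*)/(1-\sigma)$ takes every value in $(0,1)$, and we choose $v$ so that it equals $\tanh(a_0/2)$. The continuity of the particle flux determines $n_*$. From $ns=\vr^{1/(1+\sigma)}$ we then get
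\[
(1+\sigma)\log\frac{s_*}{s_\pm}=\Phi(v_*)-\Phi(v),\qquad \Phi(v)=\sigma\log v+\frac{1-\sigma}2\log(1-v^2).
\]
This vanishes for $v=\sqrt\sigma$, and its derivative with respect to $\log v$ is
\[
\frac{(1+\sigma)(v-v_*)^2}{(1-v^2)(1-v_*^2)}>0.
\]
Hence $s_*>s_\pm$.

Put $u_*=\pa_t$ and $\mu_1=-\mu_0=v_*$, so that $N_*\xi_0>0>N_*\xi_1$. Since $U=0$ and $c^2=\Gamma=\sigma\neq\frac13$, Theorem \ref{t:small} applies to the middle state. It gives \eqref{eq:ssRH} and \eqref{eq:sssub}. For small $\ep$ we have $s_1>s_\pm$, which is \eqref{eq:ssadm}. All terms in \eqref{eq:ssgrav} vanish. So Proposition \ref{p:ss} provides an admissible weak solution for small $t\ge0$.

Before attaching it to the past we undo the map $\Psi$ near $t=0$. Let $\vartheta$ be a smooth function of the polar angle in the $(t,x)$-plane, equal to $1$ near the positive $x$-axis and to $0$ near the negative one. As $\Psi-{\rm id}$ vanishes to third order on $\Sigma$ and is small in $C^1$, the map ${\rm id}+\vartheta(\Psi-{\rm id})$ is a $C^{2,1}$ diffeomorphism. It fixes $\{t=0\}$, and its differential on $\Sigma$ is the identity. We push the solution forward by this map. It then equals the original outer solutions near $\{t=0,\ x\ne0\}$, and together with the solution for $t\le0$ it defines a $C^{1,1}$ metric. The particle conservation law and \eqref{eq:entropy} hold across $\Sigma$, because $\Sigma$ has codimension two.

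For small $\tau>0$ we restrict these solutions to
\[
\{-\tau\le t<\tau_\ep,\ |x|<2\tau-2t\}\times\TT^2,
\]
where $\tau_\ep>0$ is sufficiently small. The lateral boundary is spacelike. So we obtain admissible developments of the Lipschitz data induced on $\{t=-\tau,\ |x|<4\tau\}$, and they all coincide for $t\le0$.

Suppose that two of them have embeddings $\Theta_1,\Theta_2$ into a third development. These maps agree to first order on the initial slice. Every point with $t<0$ lies on a timelike geodesic issuing from that slice, and geodesics of a $C^{1,1}$ metric are determined by their initial data. Hence $\Theta_1=\Theta_2$ for $t\le0$, and \eqref{eq:Theta} holds at every $y\in\Sigma$. The argument of Section \ref{ss:distinct} now gives infinitely many pairwise incompatible developments. \qed

\section{Concluding Remarks}\label{s:conclude}

\begin{remark}
Theorem \ref{t:main} remains true with a cosmological constant, because the additional term contains no derivatives of $g$. The computation at the end of Section \ref{s:patch} also shows that our solutions satisfy $\Div_g(F(s)N)\ge0$ for every non-decreasing $F\in C^1$. So this stronger form of the second law does not restore uniqueness.
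\end{remark}

\begin{remark}
In \cite{KKMM} the oscillating region ends at a contact discontinuity. In Theorem \ref{t:main} the second interface is crossed by the fluid, which receives there the entropy it did not receive at the shock. This makes both inequalities in \eqref{eq:ssadm} strict, and for that reason it suffices to verify them on $\Sigma$.
\end{remark}

\begin{remark}
Several cases are not covered. For pure radiation, $p=\vr/3$, the relaxed states lie in the hyperplane $\tr_gT=0$, and every step would have to preserve the vanishing of the scalar curvature exactly. Data which violate \eqref{eq:grav}, or whose jump emits a rarefaction wave, call for outer solutions that are not smooth. Our developments are local in time, and the data in Theorem \ref{t:lip} are Lipschitz continuous but not smooth. Finally, the results say nothing about uniqueness among piecewise smooth solutions or within a symmetry class.
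\end{remark}

\end{document}
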